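# Ramanujan's congruences are the only partition congruences with cube-free modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $m$ is cube-free, $\ell$ is prime, and $p(mn+\beta)\equiv 0 \pmod \ell$ for all $n$, then this congruence is a special case of one of Ramanujan's three congruences. In particular there are no new congruences with modulus $\ell Q$ or $\ell Q^2$, which answers a question of Ahlgren, Beckwith and Raum. For arbitrary $m$ we show that every such congruence is equivalent to an explicit Hecke relation. Both results follow from an analogue of Ihara's lemma in half-integral weight. That lemma also removes the congruence restrictions from a theorem of Wiles on class numbers.

## 1. Introduction

Let $p(n)$ be the partition function. We study congruences
$$p(mn+\beta)\equiv 0\pmod \ell\quad\text{for all } n\ge 0, \tag{1}$$
where $\ell$ is prime and $0\le\beta<m$. Ramanujan proved (1) for $m=\ell\in\{5,7,11\}$ and $24\beta\equiv1\pmod\ell$.

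### Previous results

Radu [Ra1, Ra2] proved that (1) forces
$$\ell\ge5,\qquad \ell\mid m,\qquad \left(\tfrac{1-24\beta}{\ell}\right)\ne1. \tag{2}$$
Kiming–Olsson [KO] and Ahlgren–Boylan [ABo] showed that Ramanujan's congruences are the only ones with $m=\ell$. On the other hand, for every $\ell\geq 5$ there are infinitely many primes $Q$ giving congruences with $m=\ell Q^4$ (Ono [On], Ahlgren–Ono [AO]). The same is true for $m=\ell Q^3$ (Atkin [At] for some small $\ell$, Ahlgren–Allen–Tang [AAT] in general).

Ahlgren, Beckwith and Raum [ABR] asked whether there are new congruences with $m=\ell Q$ or $m=\ell Q^2$, and speculated that there are none. For $m=\ell Q$ the best result is due to Ahlgren and Beckwith [AB]: for each $\ell$, the primes $Q$ that give a new congruence have density zero. For $m=\ell Q^2$, [ABR] gives criteria and computations. To our knowledge, neither case had been settled for a single $\ell\geq 5$.

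### New results

**Theorem 1.** *If (1) holds, then one of the following is true.*

1. *$\ell\in\{5,7,11\}$, $\ell\mid m$ and $24\beta\equiv 1\pmod \ell$, so that (1) is a special case of a congruence of Ramanujan.*
2. *There is a prime $Q\ge5$ with $Q^3\mid m$ and $Q^2\mid 24\beta-1$.*

In fact we classify all congruences (1). Put $c(n)=p\left(\frac{n+1}{24}\right)$ and
$$\mathcal P=\eta(24\tau)^{-1}=\sum c(n)q^n\in\mathbb F_\ell((q)).$$
For a prime $Q\nmid6\ell$, let $\mathcal T_Q$ be the Hecke operator of weight $-1/2$:
$$\Big(\sum a(n)q^n\Big)\Big|\mathcal T_Q=\sum\Big(a(Q^2n)+Q^{-2}\left(\tfrac{-3n}{Q}\right)a(n)+Q^{-3}a(n/Q^2)\Big)q^n .$$
For $s\in\{0,\pm1\}$ define polynomials $\Phi_j=\Phi_j^{Q,s}\in\mathbb F_\ell[X]$ by
$$\Phi_0=1,\qquad \Phi_1=X-sQ^{-2},\qquad \Phi_{j+1}=X\Phi_j-Q^{-3}\Phi_{j-1}.$$

**Theorem 2.** *Assume (2). Put $b=24\beta-1$ and $e=\operatorname{ord}_\ell m$. Let $C$ be the set of integers congruent modulo $\ell^e$ to $u^2b$ for some $u$ prime to $\ell$, and let $\mathcal P_C=\sum_{n\in C}c(n)q^n$. For each prime $Q\nmid 6\ell$ with $\operatorname{ord}_Qb<\operatorname{ord}_Qm$, put*
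$$j_Q=\lfloor \tfrac12\operatorname{ord}_Qb\rfloor,\qquad s_Q=\Big(\frac{-3b/Q^{2j_Q}}{Q}\Big).$$
*Then (1) holds if and only if*
$$\mathcal P_C\,\Big|\prod_Q\Phi^{Q,s_Q}_{j_Q}(\mathcal T_Q)=0,$$
*where the product runs over these primes.*

For $m=\ell Q^3$ and $Q^2\,\|\,b$, this is Atkin's condition $\mathcal P_C|\mathcal T_Q=s_QQ^{-2}\mathcal P_C$. For $m=\ell Q^4$ and $Q^3\,\|\,b$, it is Ono's condition $\mathcal P_C|\mathcal T_Q=0$. Sufficiency in Theorem 2 is their argument; the new statement is necessity. Raum [Rm] had shown that a congruence either constrains Hecke eigenvalues or produces a congruence with cube-free modulus. He obtained partial converses under the assumption that the second alternative does not occur.

Both theorems come from a general result. An *exponent* of $\sum a(n)q^n$ is an integer $n$ with $a(n)\neq0$.

**Theorem 3.** *Let $\ell\ge5$ be prime, $4\mid N$ and $\ell\nmid N$. Let $f\in\overline{\mathbb F}_\ell[[q]]$ be the reduction of a cusp form of half-integral weight on $\Gamma_1(N)$. Suppose that $f$ has an exponent whose squarefree part does not divide $3N\ell$. Let $M$ be cube-free and prime to $N\ell$, and let $b\in\mathbb Z$. Then the exponents $n\equiv b\pmod M$ of $f$ have infinitely many distinct squarefree parts.*

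Some hypothesis on $f$ is needed to exclude unary theta series, and Atkin's congruences show that "cube-free" cannot be dropped. Earlier theorems of this kind either take $\ell$ large (Ono–Skinner [OS]) or exclude certain Hecke eigenvalues at the primes dividing $M$ (Bruinier [Br]). For fixed $f$ and $\ell$, the excluded eigenvalues occur at a positive proportion of primes.

**Corollary 4.** *Let $\ell\ge5$ be prime, and let $S_0,S_+,S_-$ be disjoint finite sets of odd primes different from $\ell$. There are infinitely many imaginary quadratic fields with class number prime to $\ell$ in which the primes of $S_0$ ramify, those of $S_+$ split, and those of $S_-$ are inert.*

Wiles [Wi] proved this under congruence conditions modulo $4\ell$ on the primes in each of the three sets. Beckwith, Raum and Richter [BRR] treated arbitrary sets of split primes.

### Method

Suppose that $f$ vanishes on a residue class modulo $Q^2$. In §3 we reduce to the case where many products $f\vartheta$, with $\vartheta$ a unary theta series, are killed by the integral weight Hecke operator $T_Q$. In §5 we arrange that one such product has a component with large Galois image. By varying $\vartheta$, we then write this component as the trace of a form killed by $T_Q$ from a Taylor–Wiles level. A dimension count for deformation rings (§4) shows that this is impossible.

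Section 3 reworks ideas from [Br], [ABR] and [Rm]. Section 4 is the Taylor–Wiles argument [TW] in Kisin's form [Ki1]. The auxiliary prime $r$ in §5 imitates the good dihedral primes of Khare–Wintenberger [KW]. The use of deformation theory to prove indivisibility goes back to [Wi].

## 2. Notation and standard facts

Fix a prime $\ell\geq5$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$. Let $\theta=\sum_{y\in\mathbb Z}q^{y^2}$. In weight $\kappa\in\frac12\mathbb Z$, the group $\Gamma_0(4)$ acts by
$$(f|\gamma)(\tau)=\big(\theta(\gamma\tau)/\theta(\tau)\big)^{-2\kappa}f(\gamma\tau).$$
This action is compatible with products. "Half-integral" means $\kappa\notin\mathbb Z$.

For a congruence subgroup $\Gamma\subset\Gamma_1(4)$ of level prime to $\ell$, let $\overline M_\kappa(\Gamma)\supset\overline S_\kappa(\Gamma)$ be the $\overline{\mathbb F}_\ell$-spaces of reductions of modular forms and cusp forms with $\ell$-integral $q$-expansion. Write $\overline M_\kappa(N)$ and $\overline S_\kappa(N)$ when $\Gamma=\Gamma_1(N)$.

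We may double $N$, and we may raise the weight by multiplying by $E_{\ell-1}\equiv1$. So in Lemma 2.1 and §§3–5 we assume that $8\mid N$, that $\ell\nmid N$, and that cusp forms have weight greater than $2$.

For $f=\sum a(n)q^n$ put
$$f|U_d=\sum a(dn)q^n,\quad f|V_d=\sum a(n)q^{dn},\quad \Theta f=\sum na(n)q^n,\quad f_{b,M}=\sum_{n\equiv b\ (M)}a(n)q^n.$$

We use four standard facts.

**(F1)** Let $F$ be a form on $\Gamma(N)$, with poles allowed at the cusps and with $\ell$-integral expansion. Here $4\mid N$, and we allow $\ell^e\,\|\,N$ with $e\geq 0$. If $\gamma\in\Gamma_0(4\ell^e)$, then $F|\gamma$ is $\ell$-integral, and it reduces to zero if and only if $F$ does. This is [DR, VII.3.12], applied after multiplying by powers of $\theta$ and $\eta^{24}$. In particular, slash operators and trace maps are defined on reductions in level prime to $\ell$.

**(F2)** Let $\Gamma'\lhd\Gamma\subset\Gamma_1(8)$ be congruence subgroups of level prime to $\ell$, and let $\kappa>2$. Then $\overline S_\kappa(\Gamma')^\Gamma=\overline S_\kappa(\Gamma)$.

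For integral $\kappa$ this is base change for Katz modular forms [Ka, §1.7]. For half-integral $\kappa$, multiply by $\theta$, which has no zeros in the upper half-plane. This identifies cusp forms with sections of $\omega^{\kappa+1/2}(-E)$ for a cuspidal divisor $E$. The degree of this bundle is at least $\kappa\deg\omega-\#\{\text{cusps}\}$, which exceeds the canonical degree. So its $H^1$ vanishes and its sections modulo $\ell$ lift.

**(F3)** If $F$ is a form on $\Gamma_1(N)$, then $F_{b,M}$ is a form on $\Gamma_1(NM^2)$, cuspidal if $F$ is. If $\gamma\in\Gamma_0(NM^2)$ has diagonal entries $a,d$, then
$$F_{b,M}|\gamma=(F|\gamma)_{a^2b,M}.$$
This follows from the usual twisting identity $F(\tau+j/M)|\gamma=(F|\gamma)(\tau+d^2j/M)$.

**(F4)** $\Theta$ maps $\overline M_\kappa(N)$ to $\overline S_{\kappa+\ell+1}(N)$, because $\Theta f$ is the reduction of the first Rankin–Cohen bracket of $f$ with $E_{\ell-1}$.

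In integral weight $k$, the space $\overline S_k(N)$ is a direct sum of generalized eigenspaces $\overline S_k(N)_{\mathfrak m}$ for the operators $T_v$ and $\langle v\rangle$ with $v\nmid N\ell$. Each system of eigenvalues $\mathfrak m$ has a semisimple odd Galois representation $\bar\rho_{\mathfrak m}$. We identify systems at different levels when their representations agree. The projection $g\mapsto g_{\mathfrak m}$ commutes with trace maps.

**Lemma 2.1.** *Let $\kappa$ be half-integral and $f=\sum a(n)q^n\in\overline S_\kappa(N)$. There is a finite Galois extension $L/\mathbb Q$, unramified outside $N\ell$, such that $f|T(v^2)=2f$ for every prime $v\equiv1\pmod{N\ell}$ that splits completely in $L$. That is,*
$$a(v^2n)+\left(\tfrac nv\right)a(n)+a(n/v^2)=2a(n)\quad\text{for all }n. \tag{3}$$

*Proof.* Write a lift of $f$ as $\sum F_i$, where each $F_i$ has a nebentypus and is an eigenform of Shimura's operators $T(v^2)$ for $v\nmid N$. Choose $j$ so that all $\ell^jF_i$ are integral. By the Shimura correspondence [Sh, Ni] and Deligne's theorem, the eigenvalues of $F_i$ are the Frobenius traces of a two-dimensional $\ell$-adic representation $\rho_i$ unramified outside $N\ell$. Let $L$ be the field cut out by all the $\rho_i$ modulo $\ell^{j+1}$. If $v$ splits completely in $L$, every eigenvalue is $2$ modulo $\ell^{j+1}$. ∎

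## 3. Local analysis at $Q$

Let $Q\nmid N\ell$ be prime and $\Gamma=\Gamma_1(N)$. The group $G=\Gamma/(\Gamma\cap\Gamma(Q))=\mathrm{SL}_2(\mathbb F_Q)$ acts on
$$\overline M_\kappa(\Gamma\cap\Gamma(Q))\subset\overline{\mathbb F}_\ell[[q^{1/Q}]].$$
Let $B^-\subset G$ be the lower triangular subgroup, and let $\chi$ be its quadratic character $\left(\frac dQ\right)$. Let $U$ be the upper unipotent subgroup; its conjugates generate $G$. The standard generator of $U$ multiplies $q^{n/Q}$ by $\zeta^n$, where $\zeta$ is a primitive $Q$th root of unity. We call its $\zeta^b$-eigenspace in a representation the *$b$-part*.

For $f\in\overline M_\kappa(N)$, the series $f(\tau/Q)$ is a $B^-$-eigenvector with character $\chi^{2\kappa}$. Choose $w=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ congruent to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo $Q$. The identity
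$$\begin{pmatrix}1&0\\0&Q\end{pmatrix}w=w'\begin{pmatrix}Q&0\\0&1\end{pmatrix},\qquad w'=\begin{pmatrix}a/Q&b\\c&Qd\end{pmatrix}\in\Gamma_0(N),$$
gives
$$f(\tau/Q)\,|\,w=f^*|V_Q, \tag{4}$$
where $f^*$ is a fixed nonzero constant times $f|w'$. The map $f\mapsto f^*$ is a bijection of $\overline S_\kappa(N)$. It is a scalar if $Q\equiv1\pmod N$.

Let $I_\chi$ and $I_1$ be the $\overline{\mathbb F}_\ell[G]$-modules induced from the characters $\chi$ and $1$ of $B^-$. Each has a canonical generator $x$, and a basis consisting of $xw$ and the $xu$ with $u\in U$. For $b\ne0$, the $b$-part is the line spanned by the projection of $x$. The $0$-part is spanned by the projection of $x$ and by $xw$.

Since $\ell\neq 2,Q$, the following hold (see [Bo, Ch. 9]).

**(R1)** $I_\chi=W_+\oplus W_-$, where $W_\pm$ is irreducible of dimension $(Q+1)/2$ and lifts to characteristic zero. The $b$-part of $W_\pm$ is a line if $b=0$ or $\left(\frac bQ\right)=\pm1$, and is zero otherwise.

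**(R2)** $I_1$ has exactly one nontrivial composition factor.

For half-integral $\kappa$, let $\iota_f$ be the $G$-map on $I_\chi$ with $x\mapsto f(\tau/Q)$, and let $\Pi_f$ be its image. For $b\neq0$, the $b$-part of $\Pi_f$ is spanned by $f_{b,Q}(\tau/Q)$. The $0$-part is spanned by $f|U_Q$ and $f^*|V_Q$.

For $\epsilon=\pm1$, say that $f$ has *property $(Q,\epsilon)$* if it has no exponent $n$ with $\left(\frac nQ\right)=\epsilon$ and no exponent $n$ with $Q\,\|\,n$.

**Lemma 3.1.** *Let $\kappa$ be half-integral and $f\in\overline S_\kappa(N)$.*

*(a) If $f_{b,Q}=0$ and $\epsilon=\left(\frac bQ\right)\neq0$, then $f$ has property $(Q,\epsilon)$, and $f|U_Q$ is a scalar multiple of $f^*|V_Q$.*

*(b) If $f_{b,Q^2}=0$ for some $b\in\mathbb Z$, then $f=f_++f_-$, where $f_\pm\in\overline S_\kappa(N)$ has property $(Q,\mp1)$.*

*Proof.* (a) We may assume $f\neq0$. The kernel of $\iota_f$ meets $W_\epsilon$ nontrivially, so it contains $W_\epsilon$. Hence $f$ has no exponent with $\left(\frac nQ\right)=\epsilon$, and the $0$-part of $\Pi_f$ is the line spanned by $f^*|V_Q$. In particular $f|U_Q$ is a series in $q^Q$.

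(b) If $Q\nmid b$, then (F3) gives $f_{a^2b,Q^2}=0$ for all $a$ prime to $Q$. So $f_{b,Q}=0$, and (a) applies.

Now let $b=Qb'$, and put $h(\tau)=(f|U_Q)(\tau/Q)$. The form $f|U_Q$ has character $\left(\frac dQ\right)$ on $\Gamma\cap\Gamma_0(Q)$, so $h$ is fixed by $B^-$. Hence there is a $G$-map on $I_1$ with $x\mapsto h$. By hypothesis, its kernel contains the projection of $x$ to the $b'$-part.

That vector is nonzero and does not involve the basis vector $xw$, so it is not fixed by $G$. Thus $U$ acts nontrivially on the kernel. As $\ell\nmid\#U$, the kernel has a nontrivial composition factor. By (R2), all composition factors of the image are trivial. So $U$, and therefore $G$, acts trivially on the image. By (F2), $h\in\overline S_\kappa(N)$.

Since $f|U_Q=h|V_Q$, the whole $0$-part of $\Pi_f$ lies in $\overline S_\kappa(N)|V_Q$. Write $x=x_++x_-$ in $I_\chi$, with $x_\pm\in W_\pm$. The vectors $x_\pm w$ are fixed by $U$. Hence $\iota_f(x_\pm w)=f_\pm^*|V_Q$ for some $f_\pm\in\overline S_\kappa(N)$. By (4), $f_\pm(\tau/Q)=\iota_f(x_\pm)$. So $f=f_++f_-$, and $f_\pm$ has no exponent with $\left(\frac nQ\right)=\mp1$. Now apply (a). ∎

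**Lemma 3.2.** *Let $k$ be an integer, and suppose that $g\in\overline S_k(N)$ has no exponent $n$ with $Q\,\|\,n$. Then $g|T_Q=0$.*

*Proof.* The form $h=g|T_Q$ is a series in $q^Q$. So $h(\tau/Q)$ is fixed by $B^-$ and $U$, and hence by $w$. By (4), $h=h^*|V_{Q^2}$. Up to a scalar, $*$ is a diamond operator, and these commute with $V_{Q^2}$. Iterating, $h$ is a series in $q^{Q^{2j}}$ for every $j$. It has no constant term, so $h=0$. ∎

## 4. Forms killed by $T_Q$ at Taylor–Wiles levels

Call a subgroup of $\mathrm{PGL}_2(\overline{\mathbb F}_\ell)$ *large* if it is conjugate to $\mathrm{PSL}_2(\mathbb F')$ or $\mathrm{PGL}_2(\mathbb F')$ for a finite subfield $\mathbb F'$ with $\#\mathbb F'\ge7$.

**Proposition 4.1.** *Let $k$ be an integer, let $\mathfrak m$ occur in $\overline S_k(N)$, and put $\bar\rho=\bar\rho_{\mathfrak m}$. Let $Q\nmid N\ell$ be prime. Let $L/\mathbb Q$ be a finite Galois extension such that $\bar\rho(G_L)$ has large projective image. Then there is a squarefree integer $P$, prime to $Q$, with the following properties.*

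1. *Every prime $v\mid P$ is $1$ modulo $N\ell$ and splits completely in $L$, and $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues.*
2. *Every $g\in\overline S_k(NP)_{\mathfrak m}$ with $g|T_Q=0$ has trace zero to $\Gamma_1(N)$.*

*Proof.* Let $\mathbb F$ be a finite field over which $\bar\rho$ is defined and which contains all its eigenvalues. Let $\mathcal O=W(\mathbb F)$, and let $S$ be the set of primes dividing $N\ell Q$. Write $\mathrm{ad}^0=\mathrm{ad}^0\bar\rho$, and put $h=\dim H^1(G_{\mathbb Q,S},\mathrm{ad}^0(1))$.

*Step 1: choice of primes.* Fix $n\ge1$ and put $L_n=L(\zeta_{N\ell^n})$. Since $\mathrm{PSL}_2(\mathbb F')$ is perfect, the projective image $H$ of $G_{L_n}$ is large. So $\mathrm{ad}^0$ is an irreducible $H$-module, and $H^1(H,\mathrm{ad}^0)=0$ by [DDT, Lemma 2.48].

Let $z$ be a cocycle representing a nonzero class in $H^1(G_{\mathbb Q,S},\mathrm{ad}^0(1))$. By inflation–restriction, applied twice, $z$ is nonzero on $K=\ker(G_{L_n}\to H)$. By irreducibility, $z(K)$ spans $\mathrm{ad}^0$. Choose $\sigma\in G_{L_n}$ such that $\bar\rho(\sigma)$ has distinct eigenvalues. After multiplying $\sigma$ by an element of $K$, we may assume that $z(\sigma)\notin(\sigma-1)\mathrm{ad}^0$.

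By Chebotarev's theorem we therefore find a set $\Sigma$ of $h$ primes outside $S$ with the following properties. Each $v\in\Sigma$ splits completely in $L_n$, each $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues, and
$$H^1(G_{\mathbb Q,S},\mathrm{ad}^0(1))\longrightarrow\bigoplus_{v\in\Sigma}H^1(G_{\mathbb F_v},\mathrm{ad}^0(1))\quad\text{is injective.} \tag{5}$$
Put $P=\prod_{v\in\Sigma}v$. Property 1 holds. We assume that property 2 fails for every $n$ and derive a contradiction. In particular, we may assume $\operatorname{tr}\bar\rho(\mathrm{Frob}_Q)=0$.

*Step 2: a quotient of the Hecke algebra.* Let $\Delta\cong(\mathbb Z/\ell^n)^h$ be the largest quotient of $(\mathbb Z/P)^\times$ killed by $\ell^n$. Let $\Gamma_\Delta$ be the kernel of $\Gamma_1(N)\cap\Gamma_0(P)\to\Delta$, and put $V=\overline S_k(\Gamma_\Delta)_{\mathfrak m}$. Tracing a counterexample to property 2 down to $\Gamma_\Delta$, we get $g\in V$ with
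$$g|T_Q=0,\qquad \sum_{d\in\Delta}g|\langle d\rangle\ne0 .$$

Let $\mathbb T$ be the localization at $\mathfrak m$ of the $\mathcal O$-algebra generated by the $T_v$ and $\langle v\rangle$, for $v\nmid N\ell P$, acting on $S_k(\Gamma_\Delta)$. It is reduced, and finite and flat over $\mathcal O$. Put $A=\mathbb T/\operatorname{Ann}(g)$. Both $\ell$ and $T_Q$ vanish in $A$. Every nonzero ideal of $\mathbb F[\Delta]$ contains $\sum_{d\in\Delta} d$, so $\mathbb F[\Delta]$ embeds in $A$.

By (F2), $V^\Delta=\overline S_k(\Gamma_1(N)\cap\Gamma_0(P))_{\mathfrak m}$. No eigenform contributing to this space is new at a prime $v\in\Sigma$. Indeed, such a form would be special at $v$, and the eigenvalues of $\bar\rho(\mathrm{Frob}_v)$ would have ratio $v\equiv1$. So $\mathbb T$ acts on $V^\Delta$ through an $\mathbb F$-algebra of dimension at most $c=\dim S_k(\Gamma_1(N))$, and $\mathfrak m^cV^\Delta=0$.

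Let $\mathfrak a$ be the augmentation ideal of $\mathbb F[\Delta]$. By induction on $i$, the ideal $\mathfrak m^{ci}$ kills $V[\mathfrak a^i]$. Since $\mathfrak a^{h\ell^n+1}=0$, we obtain
$$\mathfrak m^{c_1\ell^n}A=0, \tag{6}$$
with $c_1$ independent of $n$.

*Step 3: a lower bound.* By [Ca2] there is a lift $\rho:G_{\mathbb Q,S\cup\Sigma}\to\mathrm{GL}_2(\mathbb T)$ of $\bar\rho$ with $\operatorname{tr}\rho(\mathrm{Frob}_v)=T_v$ for $v\nmid N\ell P$. Write
$$\det\rho=\chi_{\rm cyc}^{k-1}\psi\delta,$$
where $\psi\delta$ is the diamond character, $\psi$ is the Teichmüller lift of its reduction, and $\delta$ has $\ell$-power order. The character $\psi$ does not depend on $n$, and $\delta$ is unramified at $\ell$ and $Q$.

Let $R$ be the universal ring for deformations of $\bar\rho$ that are unramified outside $S\cup\Sigma$ and have determinant $\chi_{\rm cyc}^{k-1}\psi$. The twist $\rho'=\rho\otimes\delta^{-1/2}$ gives a map $R\to\mathbb T$. Let $A'$ be the image of $R$ in $A$.

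For $v\in\Sigma$, let $d_v$ generate the corresponding factor of $\Delta$. Since $v$ divides the level only once, local–global compatibility [Ca1] gives $\operatorname{tr}\rho=1+\delta$ on inertia at $v$. So $A'$ contains $d_v^{1/2}+d_v^{-1/2}$. Over the subalgebra generated by these $h$ elements, $\mathbb F[\Delta]$ is generated as a module by $2^h$ elements. Hence
$$\dim_{\mathbb F}A'\ge2^{-h}\ell^{nh}. \tag{7}$$

*Step 4: an upper bound.* Adding frames at the primes of $S$ replaces $R$ by $R[[y_1,\dots,y_j]]$, where $j=4\#S-1$. Let $R_v^\square$ be the local lifting ring at $v$ with our fixed determinant. By (5) and the Greenberg–Wiles formula, $R[[y_1,\dots,y_j]]$ is topologically generated over $\widehat\bigotimes_{v\in S}R^\square_v$ by $h+\#S-2$ elements; see [Ki1, §3.2] or [Ge, §5].

The ring $\mathbb T[[y_1,\dots,y_j]]$ is reduced and $\mathcal O$-flat. So the map to it from $R_v^\square$ factors through the following $\mathcal O$-flat quotient $R_v$.

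- For $v\mid N$, $R_v$ is the maximal reduced flat quotient. Then $\dim R_v/\ell=3$ [Ge, §3].
- For $v=\ell$, $R_v$ is the crystalline lifting ring with Hodge–Tate weights $\{0,k-1\}$. Then $\dim R_\ell/\ell=4$ [Ki2, §3.3].
- For $v=Q$, $R_v$ is the unramified lifting ring, a power series ring over $\mathcal O$ in three variables. The universal trace of Frobenius $t_Q$ is nonzero modulo $\ell$, so $\dim R_Q/(\ell,t_Q)=2$.

The element $t_Q$ maps to a unit multiple of $T_Q$, so it vanishes in $A$. Therefore the ring
$$R_\infty=\Big(\widehat{\bigotimes}_{v\in S}R_v\Big)[[x_1,\dots,x_{h+\#S-2}]]\big/(\ell,t_Q)$$
surjects onto
$$A''=A'[y_1,\dots,y_j]/(y_1^{\ell^n},\dots,y_j^{\ell^n}).$$
The ring $R_\infty$ is independent of $n$, and
$$\dim R_\infty=3\#S+(h+\#S-2)=h+j-1 .$$

By (6), the maximal ideal of $A''$ has nilpotence index at most $(c_1+j)\ell^n$. The Hilbert–Samuel function of $R_\infty$ then gives $\dim_{\mathbb F}A''=O(\ell^{n(h+j-1)})$. But (7) gives $\dim_{\mathbb F}A''\ge2^{-h}\ell^{n(h+j)}$. This is a contradiction for large $n$. ∎

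## 5. Proof of Theorem 3

The following is our analogue of Ihara's lemma.

**Proposition 5.1.** *Let $\kappa$ be half-integral, let $f\in\overline S_\kappa(N)$, and let $Q\nmid N\ell$ be prime. If $f_{b,Q^2}=0$ for some $b$, then the squarefree part of every exponent of $f$ divides $3N\ell$.*

*Proof.* Suppose that $f$ has an exponent $D$ which is divisible to odd order by a prime $s\nmid3N\ell$. By Lemma 3.1(b) we may assume that $f$ has property $(Q,\epsilon)$ for some $\epsilon$. Put $k=\kappa+\frac12$, and let $L$ be the field attached to $f$ by Lemma 2.1.

*Step 1: two auxiliary primes.* Choose a prime $t\nmid N\ell D$ with $\left(\frac{-t}Q\right)=\epsilon$. Then choose a prime $r\ne Q$ which is a nonresidue modulo $s$ and is $1$ modulo the prime-to-$s$ part of $15Nt\ell D$. These choices ensure the following.

- $r\equiv1\pmod{Nt\ell}$, and $r$ splits in every quadratic field unramified outside $Nt\ell$.
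- $\left(\frac tr\right)=1$ and $\left(\frac Dr\right)=-1$.
- $(r+1)/2$ is prime to $30\ell$. (If $s=5$, then $r\equiv\pm2\pmod 5$.)

*Step 2: a product with a cuspidal component at $r$.* Apply §3 with $(Nt,r)$ in place of $(N,Q)$, so that now $G=\mathrm{SL}_2(\mathbb F_r)$. Put
$$X=\iota_f(W_-),\qquad Y=\Pi_{\theta(t\tau)}.$$
Since $\left(\frac Dr\right)=-1$, we have $X\cong W_-$. Since $\left(\frac tr\right)=1$, we have $Y\cong W_+$. A basis of $Y$ is given by the series
$$\sum_{y\equiv\pm i\ (r)}q^{ty^2/r},\qquad 0\le i\le (r-1)/2.$$
Let $XY$ be the span of all products. It is a quotient of $W_-\otimes W_+$.

We claim that $\dim XY\ge r+1$. Let $O_X$ and $O_Y$ be the sets of orders of vanishing at $\infty$ of the nonzero elements of $X$ and $Y$. Each has $(r+1)/2$ elements, and $\dim XY\geq\#(O_X+O_Y)$. For finite sets of real numbers with at least two elements each, $\#(O_X+O_Y)\ge\#O_X+\#O_Y$ unless both are arithmetic progressions. The set $O_Y=\{ti^2/r\}$ is not an arithmetic progression, so the claim follows.

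Let $\mathbf e$ be the sum of the central idempotents of the irreducible cuspidal representations of $G$ with trivial central character. As $r\equiv 1\pmod 4$, these representations all have dimension $r-1$. Since $\ell\nmid r(r+1)$, the idempotent $\mathbf e$ is $\ell$-integral.

The centre of $G$ acts trivially on $W_-\otimes W_+$. Since $-1$ is a square modulo $r$, (R1) shows that the $U$-invariants of $W_-\otimes W_+$ form a line. So the characteristic zero lift of this module has exactly one non-cuspidal constituent, and that constituent has one-dimensional $U$-invariants. Such a representation has dimension at most $r$. Hence $\dim(1-\mathbf e)XY\le r$, and so $\mathbf eXY\ne0$.

*Step 3: large image.* Take $0\ne g_0\in\mathbf eXY$ and put $N_1=Ntr^2$. Then $g_0(r\tau)\in\overline S_k(N_1)$. Choose $\mathfrak m$ with $g_0(r\tau)_{\mathfrak m}\neq0$, and put $\bar\rho=\bar\rho_{\mathfrak m}$.

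The form $g_0$ lifts to $\mathbf eS_k(\Gamma_1(Nt)\cap\Gamma(r))$. Every automorphic representation contributing to this space is supercuspidal of depth zero at $r$. Its type is attached to a character $\xi$ of $\mathbb F_{r^2}^\times$ with $\xi\ne\xi^r$ and $\xi(-1)=1$. By [Ca1], inertia at $r$ acts in the associated Galois representation through $\xi\oplus\xi^r$ (up to inversion), and Frobenius exchanges the two lines.

The order of $\xi^{r-1}$ is greater than $1$ and divides $(r+1)/2$. So it is odd, at least $7$, and prime to $\ell$. Now $\bar\rho$ is the reduction of one of these representations. Hence $\bar\rho$ is irreducible on the decomposition group at $r$, and the projective image of inertia at $r$ is cyclic of odd order at least $7$.

Suppose $\bar\rho$ were induced from a quadratic field. This field would be unramified at $r$, because the projective inertia group has odd order. It would then be unramified outside $Nt\ell$, so $r$ would split in it. That contradicts irreducibility at $r$.

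The groups $A_4$, $S_4$, $A_5$ and $\mathrm{PGL}_2(\mathbb F_5)$ have no element of order at least $7$. So by Dickson's classification, the projective image of $\bar\rho$ is large. The projective image of $G_L$ is a normal subgroup of it, and is nontrivial because $L$ is unramified at $r$. So it is large too.

The form $g_0(r\tau)$ is a sum of products, and one of them has a nonzero $\mathfrak m$-component. Thus there is a form $g=f_1\vartheta\in\overline S_k(N_1)$ with $g_{\mathfrak m}\ne0$, where:

- $f_1$ is a linear combination of $f(r^2\tau)$ and the series $f_{i,r}$;
- $\vartheta=\sum_y\phi(y)q^{ty^2}$ for a function $\phi$ of period $r$.

Both factors have level $N_1$. The form $f_1$ inherits property $(Q,\epsilon)$. It also inherits (3) for primes $v\equiv1\pmod{N_1\ell}$ that split completely in $L$.

*Step 4: a form killed by $T_Q$.* Apply Proposition 4.1 to $N_1,\mathfrak m,Q,L$ to obtain $P$, with $h$ prime factors, say. Put
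$$F=f_1(P^2\tau)\,\vartheta_{t,P}(\tau)\in\overline S_k(N_1P^2).$$
Suppose $Q\,\|\,n$. If $Q\nmid y$, then $\left(\frac{n-ty^2}Q\right)=\epsilon$. If $Q\mid y$, then $Q\,\|\,n-ty^2$. In neither case is $n-ty^2$ an exponent of $f_1(P^2\tau)$. So $n$ is not an exponent of $F$, and Lemma 3.2 gives
$$F|T_Q=0. \tag{8}$$

*Step 5: the trace of $F$.* For $d\mid P$, put $\Gamma_d=\Gamma_1(N_1)\cap\Gamma_0(d^2)$. The form $f_1(P^2\tau)$ is invariant under $\Gamma_P$. By (F3), the trace of $F$ to $\Gamma_P$ is
$$\begin{aligned}f_1(P^2\tau)\sum_{a\in(\mathbb Z/P^2)^\times}\vartheta_{a^2t,P}&=2^hP\,f_1(P^2\tau)\sum_{(y,P)=1}\phi(y)q^{ty^2}\\&=2^h\sum_{d\mid P}\mu(d)\,f_1(P^2\tau)\,\vartheta(d^2\tau).\end{aligned}$$
Here we used that every divisor of $P$ is $1$ modulo $\ell r$.

Let $v\mid P$ be a prime with $v\nmid d$. Consider the operator that sends a form $H$ on $\Gamma_d$ to the trace of $H(v^2\tau)$ from $\Gamma_{dv}$ to $\Gamma_d$. Up to an integral power of $v$, this is the double coset operator of $\operatorname{diag}(1,v^2)$. Since $v\equiv1\pmod{N_1\ell}$, it reduces to $T(v^2)$ in half-integral weight, and to $T_v^2-2$ in integral weight. It commutes with $V_{u^2}$ when $v\nmid u$.

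By (3), the trace of $f_1(P^2\tau)\vartheta(d^2\tau)$ from $\Gamma_P$ to $\Gamma_d$ is therefore $\big(\prod_{v\mid P/d}2\big)\,g(d^2\tau)$. The trace of $g(d^2\tau)$ from $\Gamma_d$ to $\Gamma_1(N_1)$ is $g|\prod_{v\mid d}(T_v^2-2)$. Summing over $d$, we find that the trace of $F$ to $\Gamma_1(N_1)$ is
$$2^h\,g\,\Big|\prod_{v\mid P}(4-T_v^2). \tag{9}$$

For $v\mid P$, the matrix $\bar\rho(\mathrm{Frob}_v)$ has determinant $1$ and distinct eigenvalues. So $4-T_v^2$ is invertible on $\overline S_k(N_1)_{\mathfrak m}$, and the $\mathfrak m$-component of (9) is nonzero.

Now take the $\mathfrak m$-component of the trace of $F$ to $\Gamma_1(N_1P)$. It is killed by $T_Q$, by (8), and its trace to $\Gamma_1(N_1)$ is nonzero. This contradicts Proposition 4.1. ∎

**Proof of Theorem 3.** Call a series *thin* if its exponents have only finitely many squarefree parts.

If $f$ were thin, we could choose a prime $Q\nmid N\ell$ modulo which all these squarefree parts are residues. Then $f_{b',Q^2}=0$ for a nonresidue $b'$, and Proposition 5.1 would contradict the hypothesis on $f$. So $f$ is not thin.

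By (F3) and induction on the primes dividing $M$, it now suffices to prove the following: if $f\in\overline S_\kappa(N)$ is not thin and $Q\nmid N\ell$ is prime, then $f_{b,Q^2}$ is not thin.

Suppose that $f_{b,Q^2}$ is thin, with squarefree parts $t_1,\dots,t_j$. Choose an exponent $D$ of $f$ that is divisible to odd order by a prime not dividing $3N\ell t_1\cdots t_j$. Choose a prime $r\nmid N\ell QD$ with $\left(\frac Dr\right)=-1$ and $\left(\frac{t_i}r\right)=1$ for all $i$. Let $f'$ be the part of $f$ supported on nonresidues modulo $r$. Then $f'\in\overline S_\kappa(Nr^2)$, $f'_{b,Q^2}=0$, and $D$ is an exponent of $f'$. This contradicts Proposition 5.1. ∎

**Proof of Corollary 4.** Write $\theta^3=\sum r_3(n)q^n$. By (F4), $\sum nr_3(n)q^n$ is the reduction of a cusp form on $\Gamma_1(4)$. Since $r_3(5)=r_3(11)=24$, at least one of $5$ and $11$ is an exponent, and Theorem 3 applies.

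Let $M$ be the product of the squares of the given primes. Choose $b$ with $Q\,\|\,b$ for $Q\in S_0$, and with $\left(\frac{-b}Q\right)=\pm1$ for $Q\in S_\pm$. We obtain infinitely many fields $\mathbb Q(\sqrt{-n})$ with $n\equiv b\pmod M$ and $\ell\nmid r_3(n)$. They have the required local behaviour. By Gauss's formula, $r_3(n)$ is an integer multiple of the class number of $\mathbb Q(\sqrt{-n})$. ∎

## 6. The partition function

In this section all forms on $\mathrm{SL}_2(\mathbb Z)$ are evaluated at $24\tau$. Thus $\eta=\sum_{x\ge1}\left(\frac{12}x\right)q^{x^2}$ and $\mathcal P=1/\eta$.

For $j$ prime to $24$, let $\mathcal E_\kappa(j)\subset\mathbb F_\ell[[q]]$ be the space of reductions of cusp forms on $\mathrm{SL}_2(\mathbb Z)$ with weight $\kappa$ and the multiplier of $\eta^j$. Its elements lie in $\overline S_\kappa(576)$, are eigenvectors for $\Gamma_0(576)$, and have exponents congruent to $j$ modulo $24$. Put $\mathcal E=\mathcal E_{\ell/2-1}(-\ell)$.

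We use the following facts from [ABR, §§1–2]. The nonvanishing statements are the theorems of [KO] and [ABo].

- The series $\mathcal P_-=\sum_{(-n/\ell)=-1}c(n)q^n$ is a nonzero element of $\mathcal E_{(\ell^2-2)/2}(-1)$.
- The series $\mathcal P|U_\ell$ lies in $\mathcal E$, and it is nonzero if $\ell\ge13$.
- For primes $Q\nmid 6\ell$, the space $\mathcal E_\kappa(j)$ is stable under the Hecke operator
$$a(n)\mapsto a(Q^2n)+Q^{\kappa-\frac32}\left(\tfrac{-1}Q\right)^{\kappa-\frac12}\left(\tfrac{12n}Q\right)a(n)+Q^{2\kappa-2}a(n/Q^2).$$

For $\kappa=(\ell^2-2)/2$, this operator is $\mathcal T_Q$. For $\kappa=\ell/2-1$, quadratic reciprocity shows that $U_\ell$ intertwines $\mathcal T_Q$ with it. So for every polynomial $\Phi$ in the $\mathcal T_Q$ we have
$$\mathcal P_-|\Phi\in\mathcal E_{(\ell^2-2)/2}(-1),\qquad \mathcal P|\Phi|U_\ell\in\mathcal E. \tag{10}$$

For a series $F$, let
$$F^\pm=\tfrac12\big(\Theta^{\ell-1}\pm\Theta^{(\ell-1)/2}\big)F.$$
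This is the part of $F$ supported on the $n$ with $\left(\frac n\ell\right)=\pm1$.

We write $w(g)$ for the filtration of a level one form $g$ of integral weight modulo $\ell$. By [Se], $w(\Theta g)=w(g)+\ell+1$ if $\ell\nmid w(g)$, and $w(g|U_\ell)\le\ell+(w(g)-1)/\ell$.

**Lemma 6.1.** *Let $0\ne F\in\mathcal E$.*

*(a) $F|U_\ell\in\mathcal E_{\ell-3/2}(-1)$ and $F|U_\ell^2\in\mathcal E$.*

*(b) $F|U_\ell$, $F^+$ and $F^-$ are all nonzero.*

*(c) Some exponent of $F^+$ is not a square.*

*Proof.* The product $g=\eta^\ell F$ is a nonzero cusp form of level one and weight $\ell-1$. In particular $\ell\geq 13$. Multiplication by $\eta^\ell$ commutes with $\Theta$.

(a) Let $H\in\mathcal E_\kappa(j)$, and choose $0<i<24$ with $j+\ell i\equiv0\pmod{24}$. Then $i$ is odd, and $(\eta^{\ell i}H)|U_\ell=\eta^i(H|U_\ell)$. Applying the filtration bound and dividing by $\eta^i$, we get $H|U_\ell\in\mathcal E_{\kappa'}(\ell j)$, where
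$$\kappa'\le\ell+\frac{\kappa-1}\ell,\qquad \kappa'\equiv\kappa+\frac{\ell-1}2\pmod{\ell-1}.$$
Use this for $\kappa=\ell/2-1$, and then for $\kappa=\ell-3/2$.

(b) We have $w(g)=\ell-1$. So $\Theta g\neq0$, and hence $\Theta^2g\ne0$. Let $\partial$ be the Serre derivative. In weight $k$, before the substitution $\tau\mapsto24\tau$, we have
$$\Theta^2g=\partial^2g+\tfrac{k+1}6E_2\,\partial g+\tfrac{k(k+1)}{144}E_2^2g-\tfrac k{144}E_4g .$$
For $k=\ell-1$ the terms involving $E_2$ vanish modulo $\ell$. So $\Theta^2g$ is a cusp form of weight $\ell+3$. There are no cusp forms of weight $4$, so its filtration is $\ell+3$. It follows that
$$w(\Theta^{2+i}g)=\ell+3+i(\ell+1)\qquad(0\le i\le\ell-3).$$
Taking $i=\ell-3$ gives $\Theta^{\ell-1}g\ne g$, so $F|U_\ell\ne0$. Taking $i=(\ell-1)/2$ gives
$$w(\eta^\ell\,\Theta^2F^\pm)=\ell+3+\tfrac{\ell^2-1}2. \tag{11}$$
In particular $F^\pm\ne0$.

(c) Suppose that all exponents of $F^+$ are squares. Then $\ell\equiv-1\pmod{24}$. Put $i=(\ell+5)/4$. The forms $\Theta^2F^+$ and $\Theta^i\eta$ have the same multiplier, and their weights are congruent modulo $\ell-1$. Choose $\lambda$ so that
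$$H=\Theta^2F^+-\lambda\Theta^i\eta=\sum a(n)q^n$$
has $a(1)=0$.

All exponents of $H$ are squares prime to $6\ell$, and $H$ is an eigenvector for $\Gamma_0(576)$. By Lemma 3.1(a), for each prime $Q\nmid6\ell$ there is a scalar $\lambda_Q$ with $H|U_Q=\lambda_QH|V_Q$. So $a(Q^2n)=\lambda_Qa(n)$ for all $n$, and hence $H=0$. This gives $w(\eta^\ell\Theta^2F^+)\le(\ell+1)(\ell+7)/4$, which contradicts (11). ∎

From now on we assume (2) and use the notation of Theorem 2.

**Lemma 6.2.** *Let $\Phi$ be a polynomial in the $\mathcal T_Q$. Then $\mathcal P_C|\Phi\in\overline S_\kappa(576)$ for some half-integral $\kappa$. If it is nonzero, it has an exponent whose squarefree part does not divide $6\ell$.*

*Proof.* The $\mathcal T_Q$ commute with restriction to $C$. If $\ell\nmid b$, then $\mathcal P_C=\mathcal P_-$. If $\ell\mid b$, put $F=\mathcal P|\Phi|U_\ell$. Then
$$\mathcal P_C|\Phi=\begin{cases}(F|U_\ell^{e-1})|V_\ell^e&\text{if }\ell^e\mid b,\\ (F|U_\ell^{i-1})^\pm|V_\ell^i&\text{if }\ell^i\,\|\,b\text{ with }i<e.\end{cases} \tag{12}$$
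On $\mathbb F_\ell[[q]]$, the operator $V_\ell$ is the $\ell$th power map. So the first claim follows from (10), Lemma 6.1(a) and (F4).

Suppose that $\mathcal P_C|\Phi\ne0$ and that all its squarefree parts divide $6\ell$. Its exponents are $-1$ modulo $24$, so each has the form $\ell^ix^2$ with $i$ odd and $\ell\nmid x$. Fix an $i$ that occurs. Then $C$ contains every $\ell^in$ with $\left(\frac n\ell\right)=1$. By (10) and Lemma 6.1(a), $F'=\mathcal P|\Phi|U_\ell^i$ lies in $\mathcal E$. It is nonzero, and all exponents of $(F')^+$ are squares. This contradicts Lemma 6.1(c). ∎

**Proof of Theorem 2.** The congruence (1) says that $\mathcal P_{b,24m}=0$. The function $1/\eta(24\tau)$ is a weakly holomorphic form with character on $\Gamma_0(576)$. So (F1) and (F3) show that (1) implies $\mathcal P_{u^2b,24m}=0$ for all $u$ prime to $6m$. (This is Radu's square-class theorem [Ra1].)

All integers congruent to $-1$ modulo $24$ lie in one square class of $\mathbb Z_2^\times\times\mathbb Z_3^\times$. Let $M$ be the prime-to-$6\ell$ part of $m$, and write $\mathcal P_C=\sum a(n)q^n$. By the Chinese remainder theorem, (1) is equivalent to
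$$a(n)=0\quad\text{whenever } n\equiv u^2b\pmod M\text{ with }(u,M)=1. \tag{13}$$

Induction on $j$ gives the following identity for any series $f$. If $Q^2\nmid n$ and $s=\left(\frac{-3n}Q\right)$, then
$$\text{the } n\text{th coefficient of } f|\Phi_j^{Q,s}(\mathcal T_Q)\text{ is the }(Q^{2j}n)\text{th coefficient of } f. \tag{14}$$
Let $I$ be the set of primes in the product in Theorem 2, let $\Phi$ be that product, and put $d=\prod_{Q\in I}Q^{j_Q}$.

Suppose first that $\mathcal P_C|\Phi=0$. Every integer in (13) has the form $d^2n$, with $Q^2\nmid n$ and $\left(\frac{-3n}Q\right)=s_Q$ for all $Q\in I$. So (13) follows from (14).

Conversely, assume (13). Let $J$ be the set of primes dividing $M$ that are not in $I$. For $Q\in J$ choose any $j_Q\ge\operatorname{ord}_QM$, and put
$$\Psi=\prod_{Q\in J}\Phi^{Q,1}_{j_Q}(\mathcal T_Q),\qquad d'=\prod_{Q\in J}Q^{j_Q},\qquad M_0=\prod_{Q\mid M}Q^2.$$
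Choose $b_0$ with $b_0\equiv b/Q^{2j_Q}\pmod{Q^2}$ for $Q\in I$, and with $\left(\frac{-3b_0}Q\right)=1$ for $Q\in J$.

If $n\equiv b_0\pmod{M_0}$, then $(dd')^2n\equiv u^2b\pmod M$ for some unit $u$. At $Q\in I$ this holds because $1+Q\mathbb Z_Q$ consists of squares. At $Q\in J$ both sides vanish. So (13) and (14) give
$$(\mathcal P_C|\Phi\Psi)_{b_0,M_0}=0.$$
The modulus $M_0$ is cube-free and prime to $6\ell$. Hence Theorem 3 and Lemma 6.2 give $\mathcal P_C|\Phi\Psi=0$.

By the recurrence, $\Phi_j^{Q,1}$ and $\Phi_{j+1}^{Q,1}$ are coprime for every $j$. So, as the $j_Q$ with $Q\in J$ vary, the operators $\Psi$ generate the unit ideal of $\mathbb F_\ell[\mathcal T_Q:Q\in J]$. Therefore $\mathcal P_C|\Phi=0$. ∎

**Proof of Theorem 1.** Assume (1), so that (2) holds, and suppose that the second alternative of Theorem 1 fails. Then every $j_Q$ in Theorem 2 is zero, so $\mathcal P_C=0$. Since $\mathcal P_-\neq0$, we must have $\ell\mid b$.

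The second alternative also fails for $Q=\ell$, so $e\le2$ or $\ell\,\|\,b$. Put $F=\mathcal P|U_\ell$. By (12), $\mathcal P_C$ is one of
$$F|V_\ell,\qquad F^\pm|V_\ell,\qquad (F|U_\ell)|V_\ell^2.$$
By Lemma 6.1(b), $F=0$. Hence $\ell\in\{5,7,11\}$, and the first alternative holds. ∎
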